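\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=25mm, right=25mm]{geometry}
\newtheorem{Def}{\bf Definition}[subsection]
\newtheorem{Thm}[Def]{\bf Theorem}
\newtheorem{Lem}[Def]{\bf Lemma}
\newtheorem{Cor}[Def]{\bf Corollary}
\newtheorem{Pro}[Def]{\bf Proposition}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\bet}{\beta_1^{(2)}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{\bf The First $\ell^2$-Betti Number, Exactness and Condition (AO)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Exactness of a group acting on a tree is decided by the vertex stabilizers. We show that a similar reduction holds for every countable group, with $\ell^2$-cohomology in place of the tree: a group is exact if and only if its almost malnormal subgroups with vanishing first $\ell^2$-Betti number are exact. The same subgroups control weak exactness of reduced crossed products. In the last section, we prove that every exact group is bi-exact relative to these subgroups, and is bi-exact if and only if they are. In particular, a proper cocycle into a multiple of the regular representation forces both exactness and bi-exactness.
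\end{abstract}

\section{\bf Introduction}

Exactness of a discrete group $\Gamma$ can be read off from its von Neumann algebra. By a theorem of Ozawa \cite{Oz07}, it is equivalent to weak exactness of $L\Gamma$ in the sense of Kirchberg \cite{Ki}. Isono \cite{Is} extended this notion to a $C^*$-algebra sitting inside a von Neumann algebra. He used the extension to obtain permanence properties and to supply the approximation hypothesis needed with condition (AO). Two problems underlie that work. One is to find the pieces of a group or an algebra that are responsible for its exactness. The other is to decide how much exactness must be assumed before Ozawa's solidity argument \cite{Oz04} can run.

Good answers are known in the presence of a tree or a hyperbolic graph. Exactness passes to amalgamated free products \cite{Dy}, and the corresponding problem for von Neumann algebras, left open in \cite{Is}, was settled by Toyosawa \cite{To}. A relatively hyperbolic group is exact if its peripheral subgroups are \cite{Oz06}. Relative bi-exactness in these settings is treated in \cite[Chapter 15]{BO}, \cite{TY} and \cite{CTY}. In all these results the pieces are given in advance by the geometry.

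Cocycles into the regular representation are a much more flexible substitute for trees. Peterson \cite{Pe} used them to prove primeness, and Peterson and Thom \cite{PT} showed that subgroups with vanishing first $\ell^2$-Betti number $\bet$ behave in many ways like subgroups of free factors. But an affine action on a Hilbert space has no evident bearing on exactness: Osajda \cite{Os} constructed non-exact groups that act properly on a Hilbert space. Accordingly, exactness is a separate hypothesis when cocycles or derivations are used to obtain (AO) and related boundary properties; see \cite{CS}, \cite{Di} and \cite[Theorem 7.11]{DP}.

We prove that such cocycles do control exactness. A subgroup $H\leq\Gamma$ is \emph{almost malnormal} if $H\cap gHg^{-1}$ is finite for all $g\notin H$. Put
\[
\cG(\Gamma):=\{H\leq \Gamma\mid H \text{ is almost malnormal and } \bet(H)=0\}.
\]

\begin{Thm}[Corollary \ref{exact} and Theorem \ref{biexact}]\label{main}
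Let $\Gamma$ be any countable group.
\begin{itemize}
\item[$(1)$] $\Gamma$ is exact if and only if every member of $\cG(\Gamma)$ is exact.
\item[$(2)$] If $\Gamma$ is exact, then it is bi-exact relative to $\cG(\Gamma)$.
\item[$(3)$] $\Gamma$ is bi-exact if and only if every member of $\cG(\Gamma)$ is bi-exact.
\end{itemize}
\end{Thm}

Thus every non-exact group contains a non-exact subgroup with $\bet=0$. No splitting, finiteness or accessibility condition is assumed. For a single cocycle, the theorem takes the following form.

\begin{Cor}[Corollary \ref{cocycle}]
Let $b$ be a cocycle of $\Gamma$ into a multiple of the regular representation. If every subgroup on which $b$ is bounded is exact (respectively, bi-exact), then so is $\Gamma$. In particular, $\Gamma$ is bi-exact if $b$ is proper.
\end{Cor}

The first part of Theorem \ref{main} is a special case of a permanence property for Isono's weak exactness.

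\begin{Thm}[Theorem \ref{weak}]
Let $\Gamma$ act on a $C^*$-algebra $A$, and let $N$ be a von Neumann algebra containing $A\rtimes_r\Gamma$. If $A\rtimes_rH$ is weakly exact in $N$ for all $H\in\cG(\Gamma)$, then $A\rtimes_r\Gamma$ is weakly exact in $N$.
\end{Thm}

Consequences for relative commutants and prime factors are given in Subsection \ref{factors}. The results say nothing about a group with $\bet(\Gamma)=0$, since then $\Gamma\in\cG(\Gamma)$. We do not treat derivations on general von Neumann algebras, or cocycles into representations that are only weakly contained in the regular one.

Here is the idea of the proof. We take a representation that witnesses non-exactness and twist it by the Gaussian representation of a cocycle. Some part of the result must be disjoint from the regular representation. On this part we show that the annihilation operators give rise to commuting \emph{self-adjoint} operators. Their joint spectrum is a random point of the affine space, which plays the role of a vertex of the Bass--Serre tree. Self-adjointness comes from a norm inequality, proved by a free central limit argument. The diffuse part of the random point carries an amenable action, so the representation is induced from point stabilizers. The same amenability statement allows us to repeat this reduction infinitely often.

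The Gaussian deformation we use is that of \cite{PS}, \cite{Si}. The chain of amalgamated free products in Section \ref{temp} is the Markov dilation of \cite{AD}, and is a discrete form of Dabrowski's free dilations \cite{Da}, \cite{DI}. The passage from a cocycle to maps that are small at infinity follows \cite{CS}, \cite{Di}. Exactness of Cayley graphs with proper free effective resistance can also be approached by combining \cite{AALO} and \cite{El}; we do not use this route. For general background we rely on \cite{BO}.
\\[1em]
${\bf \bullet Notation}$

\nopagebreak
Groups are countable and discrete, and $C^*$-algebras other than ideals are unital. The symbols $\odot$ and $\otimes$ stand for algebraic and minimal tensor products. We write $u_g$ for the canonical unitaries, $\lambda$ for the left regular representation, and $\Gamma_y$ for the stabilizer of a point $y$. The set $\Prob(\Gamma)$ of probability measures on $\Gamma$ carries the $\ell^1$-norm and the left translation action. We put $\partial\Gamma:=\beta\Gamma\setminus\Gamma$.

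\section{\bf Preliminaries}

\subsection{\bf Weak exactness and tempered modules}\label{modules}

Let $A$ be a $C^*$-subalgebra of a von Neumann algebra $N$. Following \cite[Definition 3.1.1]{Is}, $A$ is \emph{weakly exact in $N$} if the following holds for every ideal $J$ in a $C^*$-algebra $B$. Each representation of $A\otimes B$ that vanishes on $A\otimes J$ and is $\sigma$-weakly continuous on $A$ induces a representation of $A\otimes(B/J)$. For $N=A^{**}$ this is exactness of $A$, and an exact $A$ is weakly exact in every $N$. If $A$ is $\sigma$-weakly dense and weakly exact in $N$, and $N_*$ is separable, then $N$ is weakly exact \cite[Corollary 3.1.5]{Is}.

Let $\Gamma$ act on a $C^*$-algebra $C$. A \emph{$(C,\Gamma)$-module} is a Hilbert space $\cK$ with a covariant representation. We write $\rho$ for the representation of $C_c(\Gamma,C)$ and put $\rho_g:=\rho(u_g)$. The module is \emph{tempered} if $\rho$ extends to $C\rtimes_r\Gamma$. For a unitary representation $(\sigma,\cF)$, the space $\cK\otimes\cF$ is a module by $cu_g\mapsto\rho(cu_g)\otimes\sigma_g$. We use the following standard facts.
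\begin{itemize}
\item[(T1)] The module $\cK\otimes\ell^2(\Gamma)$ is always tempered, and $\cK\otimes\ell^2(\Gamma)\otimes\cF$ is a multiple of it. If $\cK$ is tempered, then so is $\cK\otimes\cF$.
\item[(T2)] Temperedness passes to subgroups. Conversely, let $\mathcal L\subset\cK$ be a tempered $(C,H)$-submodule with $\rho_g\mathcal L\perp\mathcal L$ for all $g\notin H$. Then the $(C,\Gamma)$-module generated by $\mathcal L$ is tempered.
\end{itemize}
The first is Fell's absorption principle. The second holds because vector states from $\mathcal L$ factor through the expectation $C\rtimes_r\Gamma\to C\rtimes_rH$.

\begin{Def}\upshape
Let $C\to D$ be an equivariant quotient map. A $(D,\Gamma)$-module is a \emph{ghost} if it is tempered over $C$, but none of its non-zero submodules is tempered over $D$.
\end{Def}

Submodules of a ghost are ghosts. Suppose a $(D,\Gamma)$-module is tempered over $C$ but not over $D$. Then it contains a non-zero ghost, namely the essential subspace of the kernel of $C\rtimes_r\Gamma\to D\rtimes_r\Gamma$.

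A \emph{covariant spectral measure} on a Borel $\Gamma$-space $Y$ is a projection valued measure $P$ with values in $\rho(C)'$ such that $P(Y)=1$ and $\rho_gP(E)\rho_g^*=P(gE)$.

\subsection{\bf Cocycles}

Put $K:=\ell^2_{\mathbb R}(\Gamma)$. A cocycle $b\colon\Gamma\to K$ satisfies $b(gk)=b(g)+\lambda_gb(k)$ and defines the affine action $g\cdot v:=b(g)+\lambda_gv$. It is bounded on a subgroup exactly when the subgroup fixes a point.

We need little about $\ell^2$-Betti numbers. Amenable groups have $\bet=0$. A non-amenable group has $\bet>0$ if and only if it has an unbounded cocycle into $\ell^2(\Gamma)$ \cite[Corollary 2.4]{PT}. By passing to the real or imaginary part, we may take this cocycle with values in $K$.

\begin{Lem}\label{bounded}
Let $H\leq\Gamma$ be non-amenable with $\bet(H)=0$. Then every cocycle of $\Gamma$ into a multiple of $\lambda$ is bounded on $H$.
\end{Lem}
\begin{proof}
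The restriction takes values in a multiple of $\ell^2(H)$, and each component is a coboundary. Hence it is a pointwise limit of coboundaries. The coboundaries form a closed set, because $H$ has no almost invariant vectors in this representation.
\end{proof}

\subsection{\bf Doubly proper spaces}

Let $I$ be a countable $\Gamma$-set. Suppose $\Gamma$ acts affinely on $\ell^2_{\mathbb R}(I)$, with the permutation representation as linear part. We call an invariant Borel subset $Y$ \emph{doubly proper} if there is an equivariant Borel map
\[
m\colon\{(y,y')\in Y\times Y\mid y\neq y'\}\longrightarrow\Prob(\Gamma).
\]
Then $\Gamma_y\cap\Gamma_{y'}$ is finite for $y\neq y'$. There are three examples.
\begin{itemize}
\item[(a)] The space $K$, with the action of any cocycle. Take $m(y,y')=|y-y'|^2/\|y-y'\|^2$.
\item[(b)] A countable $\Gamma$-set $Y$ in which pairs of distinct points have finite stabilizers. Embed it by $y\mapsto\delta_y$. On a representative of each orbit of pairs, let $m$ be the uniform measure on the stabilizer.
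\item[(c)] An inverse limit of a sequence $(Y_n)$ of sets as in (b). Embed it by $(y_n)\mapsto\sum_n2^{-n}\delta_{y_n}$, and define $m$ using the first index at which two points differ.
\end{itemize}

\begin{Lem}\label{diffuse}
Let $\nu$ be a quasi-invariant probability measure without atoms on a doubly proper space $Y$. Then there are Borel maps $\mu_n\colon Y\to\Prob(\Gamma)$ such that $\|\mu_n(gy)-g\mu_n(y)\|\to0$ in measure for every $g\in\Gamma$.
\end{Lem}
\begin{proof}
Let $\gamma^n_y$ be the law on $\mathbb R^I$ of $y+n^{-1/2}\xi$, where the $\xi(i)$ are independent standard Gaussians. The action extends to $\mathbb R^I$, and $g\gamma^n_y=\gamma^n_{gy}$. Choose $(y,\omega)$ with law $d\nu(y)\,d\gamma^n_y(\omega)$, and let $\nu^\omega$ be the conditional law of $y$ given $\omega$. For fixed $n$ the measures $\gamma_y^n$ are mutually equivalent, by the Cameron--Martin theorem. Hence $\nu^\omega$ is equivalent to $\nu$ and has no atoms. We may therefore define
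\[
\mu_n^\nu(y):=\iint m(y,y')\,d\nu^\omega(y')\,d\gamma^n_y(\omega).
\]
The construction is natural, so $\mu_n^\nu(gy)=g\mu_n^{g^{-1}\nu}(y)$ almost everywhere. Write $g^{-1}\nu=f\nu$ with $f>0$. It remains to compare $\mu_n^{f\nu}$ with $\mu_n^\nu$.

We have $(f\nu)^\omega=f\nu^\omega/\nu^\omega(f)$. Hence, for any constant $c>0$,
\[
\|(f\nu)^\omega-\nu^\omega\|\leq 2\int|f(y')/c-1|\,d\nu^\omega(y').
\]
Take $c=f(y)$, and let $y'$ be a conditionally independent copy of $y$ given $\omega$. Then
\[
\int\|\mu_n^{f\nu}-\mu_n^\nu\|\,f\,d\nu\leq2\,\mathbb E|f(y')-f(y)|\leq4\,\mathbb E\big|f(y)-\mathbb E(f(y)\mid\omega)\big|.
\]
If $f$ is replaced by a bounded uniformly continuous function of finitely many coordinates, the last expectation is at most $2\,\mathbb E|f(y)-f(\omega)|$, which tends to $0$. Such functions are dense in $L^1(\nu)$, so the last expectation tends to $0$ for every $f\in L^1(\nu)$.
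\end{proof}

\begin{Lem}\label{atomic}
Let $\cK$ be a ghost such that $\rho(C)'$ has a faithful normal state $\varphi$. Then every covariant spectral measure $P$ on a doubly proper space is atomic.
\end{Lem}
\begin{proof}
The measure $\nu:=\varphi\circ P$ is quasi-invariant, and its atoms form a countable invariant set. If the complement of this set is not null, we pass to the corresponding non-zero submodule. So we may assume that $\nu$ has no atoms. Take $\mu_n$ from Lemma \ref{diffuse} and define isometries
\[
V_n\colon\cK\to\cK\otimes\ell^2(\Gamma),\qquad V_n\xi:=\sum_h\Big(\int\mu_n(y)(h)^{1/2}\,dP(y)\Big)\xi\otimes\delta_h.
\]
They intertwine the actions of $D$, and
\[
\|(\rho_g\otimes\lambda_g)V_n\xi-V_n\rho_g\xi\|^2\leq\int\|g\mu_n(y)-\mu_n(gy)\|\,d\langle P(y)\xi,\xi\rangle\longrightarrow0.
\]
By (T1), $\cK$ is tempered over $D$, which is a contradiction.
\end{proof}

\section{\bf Tempered Modules and Affine Actions}\label{temp}

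Throughout this section we fix a cocycle $b\colon\Gamma\to K$ and put $\psi(g):=\|b(g)\|^2$, so that $\psi(k^{-1}g)=\|b(g)-b(k)\|^2$. Our goal is to produce a covariant spectral measure on $K$ from a tempered module.

\subsection{\bf A norm inequality}

For $h\in\Gamma$ and $0\leq s\leq t$, consider the kernel
\[
\phi_h^{t,s}(k,g):=\big(b(g)(h)-b(k)(h)\big)\exp\big(-(t-s)(\psi(g)+\psi(k))-s\psi(k^{-1}g)\big).
\]
Let $E\colon C\rtimes_r\Gamma\to C$ be the canonical expectation.

\begin{Pro}\label{ineq}
Let $h\in\Gamma$ and $0\leq s_0<s_1\leq t$. For a finite sum $x=\sum_gx_g$ with $x_g\in Cu_g$, put
\[
T(x):=\sum_{g,k}\Big(\int_{s_0}^{s_1}\phi_h^{t,s}(k,g)\,ds\Big)x_k^*x_g.
\]
Then $\|T(x)\|\leq\sqrt{\pi t}\,\|x\|\,\|E(xx^*)\|^{1/2}$ in $C\rtimes_r\Gamma$.
\end{Pro}
\begin{proof}
\emph{Step 1: reduction to matrix coefficients.} The coaction $x_g\mapsto x_g\otimes u_g$ embeds $C\rtimes_r\Gamma$ into $(C\rtimes_r\Gamma)\otimes C^*_\lambda(\Gamma)$. It commutes with $T$ and preserves $E(xx^*)=\sum_gx_gx_g^*$. So we may assume that the action is trivial and that $x=\sum_ga_g\otimes u_g$, where the $a_g$ are operators on a Hilbert space.

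Compressing the $a_g$ by a finite rank projection increases neither $\|x\|$ nor $\|\sum_ga_ga_g^*\|$. Moreover $T(x)$ is the strong limit of the values of $T$ on these compressions. Hence we may assume that $a_g\in\mathbb M_d$ and $\|x\|=1$. Put $\delta:=\|\sum_ga_ga_g^*\|^{1/2}$. Below we suppress the identity map of $\mathbb M_d$.

\emph{Step 2: a chain of Gaussian deformations.} Let $(X_g)_{g\in\Gamma}$ be independent standard Gaussians on a probability space $\Omega$, and put $X(v):=\sum_gv(g)X_g$ for $v\in K$. Let $\mathcal T:=L^\infty(\Omega)\mathbin{\bar\rtimes}\Gamma$ be the Bernoulli crossed product.

Fix $n$ and put $\epsilon:=\sqrt{2t/n}$. Let $\alpha$ be the trace preserving automorphism of $\mathcal T$ that fixes $L^\infty(\Omega)$ pointwise and sends $u_g$ to $e^{i\epsilon X(b(g))}u_g$. Put $W:=\operatorname{sgn}X_h$. The translates of $W$ are orthonormal and have mean zero. Hence $E_{L\Gamma}(W)=0$ and $E_{L\Gamma}(WyW)=\tau(y)$ for $y\in L\Gamma$. Since $\alpha(W)=W$, the same identities hold for $\alpha(L\Gamma)$. Also
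\begin{align}
E_{L\Gamma}(\alpha(u_g))&=e^{-t\psi(g)/n}u_g,\label{one}\\
E_{L\Gamma}(\alpha(u_k)^*W\alpha(u_g))&=\mathbb E\big[We^{i\epsilon X(b(g)-b(k))}\big]u_{k^{-1}g}\notag\\
&=\Big(i\epsilon\sqrt{2/\pi}\,\big(b(g)(h)-b(k)(h)\big)+O(\epsilon^2)\Big)u_{k^{-1}g}.\label{two}
\end{align}

Take copies $\mathcal T_1,\dots,\mathcal T_n$ of $\mathcal T$. Let $N_{j-1}$ and $N_j$ denote the copies of $L\Gamma$ and $\alpha(L\Gamma)$ in $\mathcal T_j$. Thus we identify $\alpha(u_g)\in\mathcal T_j$ with $u_g\in\mathcal T_{j+1}$, and we call this element $u_g^{(j)}\in N_j$. Let $W_j\in\mathcal T_j$ be the copy of $W$. Let $S_1,\dots,S_n$ be free semicircular elements of variance one, and form the tracial von Neumann algebra
\[
\mathcal N:=\big(\mathcal T_1\mathbin{\bar\ast}_{N_1}\mathcal T_2\mathbin{\bar\ast}_{N_2}\cdots\mathbin{\bar\ast}_{N_{n-1}}\mathcal T_n\big)\mathbin{\bar\ast}W^*(S_1,\dots,S_n).
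\]
Let $\mathcal P_j$ be generated by $\mathcal T_1,\dots,\mathcal T_j$. Let $\mathcal Q_j$ be generated by $N_j,\mathcal T_{j+1},\dots,\mathcal T_n$ and $S_1,\dots,S_{j-1}$. By associativity of amalgamated free products, $\mathcal P_j$ and $\mathcal Q_j$ are free over $N_j$, and $S_j$ is free from $\mathcal Q_j$. Therefore, for both $V=W_j$ and $V=S_j$,
\begin{equation}\label{cov}
E_{\mathcal Q_j}(V)=0,\qquad E_{\mathcal Q_j}(VyV)=\tau(y)\quad(y\in\mathcal Q_j).
\end{equation}
Indeed, if $y\in\mathcal Q_j\ominus N_j$, then $W_jyW_j$ is a reduced word orthogonal to $\mathcal Q_j$. The case $y\in N_j$ was noted above.

Put $\Lambda:=\{j\mid s_0<jt/n\leq s_1\}$ and $\tilde x:=\sum_ga_g\otimes u_g^{(n)}$, and define self-adjoint elements
\[
Z_n:=n^{-1/2}\sum_{j\in\Lambda}\tilde x^*W_j\tilde x,\qquad Z_n':=n^{-1/2}\sum_{j\in\Lambda}\tilde x^*S_j\tilde x.
\]

\emph{Step 3: the expectation of $Z_n$.} Since $W_j\in\mathcal P_j\ominus N_j$, freeness over $N_j$ and iteration of (\ref{one}) give
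\begin{align*}
E_{\mathcal P_j}\big(u_k^{(n)*}W_ju_g^{(n)}\big)&=E_{N_j}(u_k^{(n)})^*\,W_j\,E_{N_j}(u_g^{(n)})\\
&=e^{-(n-j)t(\psi(g)+\psi(k))/n}\,u_k^{(j)*}W_ju_g^{(j)}.
\end{align*}
Now apply (\ref{two}) once and (\ref{one}) another $j-1$ times to reach $N_0=L\Gamma$. Summing over $j\in\Lambda$ produces a Riemann sum, and the error terms contribute $O(n^{-1/2})$. Thus
\begin{equation}\label{limit}
E_{N_0}(Z_n)\longrightarrow\frac{2i}{\sqrt{\pi t}}\,T(x)\quad\text{in norm.}
\end{equation}

\emph{Step 4: comparison with $Z_n'$.} The element $S:=n^{-1/2}\sum_{j\in\Lambda}S_j$ is semicircular, has variance $c\leq1$, and is free from $N_n$. In the Fock model \cite{Sh} we have $S=\ell+\ell^*$ with $\ell^*y\ell=c\tau(y)$ for $y\in N_n$. Hence $\|\ell^*\tilde x\|\leq\delta$ and $\|Z_n'\|\leq2\delta$.

We pass from $Z_n$ to $Z_n'$ by Lindeberg's method, replacing $W_j$ by $S_j$ in increasing order of $j$. At the $j$-th replacement we compare the two elements $Z+n^{-1/2}\tilde x^*V\tilde x$ with $V=W_j$ and $V=S_j$. Here $Z$ and $\tilde x$ lie in $\mathbb M_d\otimes\mathcal Q_j$. For self-adjoint $Z,U$ and $\theta\in\mathbb R$, Duhamel's formula gives
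\[
\tau(e^{i\theta(Z+U)})=\tau(e^{i\theta Z})+i\theta\,\tau(Ue^{i\theta Z})-\frac{\theta^2}2\int_0^1\tau(Ue^{ir\theta Z}Ue^{i(1-r)\theta Z})\,dr+R,
\]
where $|R|\leq|\theta|^3\|U\|^3/6$. By (\ref{cov}), the first three terms are the same for the two choices of $V$. Adding the errors, we get
\[
|\tau(e^{i\theta Z_n})-\tau(e^{i\theta Z_n'})|\leq2|\theta|^3n^{-1/2}.
\]
By Fourier inversion, $\tau(f(Z_n))-\tau(f(Z_n'))\to0$ for $f\in C_c^\infty(\mathbb R)$. So for each $\delta'>\delta$, the spectral projection $e_n$ of $Z_n$ for $\{|r|>2\delta'\}$ satisfies $\tau(e_n)\to0$.

The $W_j$ are orthonormal by (\ref{cov}), so $\|Z_n\|_2\leq1$ and $\|Z_ne_n\|_1\to0$. By (\ref{limit}), the element $2i(\pi t)^{-1/2}T(x)$ is the $L^1$-limit of $E_{N_0}(Z_n(1-e_n))$. Its norm is therefore at most $2\delta'$. Letting $\delta'\downarrow\delta$ finishes the proof.
\end{proof}

\subsection{\bf Singular parts}

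For $v\in\ell^2(\Gamma)$, let $\Exp(v):=\sum_nv^{\otimes n}/\sqrt{n!}$ be the exponential vector in the symmetric Fock space. We write $v\cdot w:=\sum_hv(h)w(h)$ for the bilinear pairing. For $t\geq0$ put
\[
e_t(g):=e^{-t\psi(g)}\Exp(\sqrt{2t}\,b(g)),\qquad\text{so that}\quad\langle e_t(g),e_t(k)\rangle=e^{-t\psi(k^{-1}g)}.
\]
Let $\cF_t$ be the closed span of these vectors, with the representation $\sigma_t(g)e_t(k):=e_t(gk)$. Note that $\cF_0=\mathbb C$.

For $0\leq s<t$, the map $e_t(g)\mapsto e_s(g)\otimes e_{t-s}(g)$ is an equivariant isometry. Pairing the second leg with $\Exp(\bar v/\sqrt{2(t-s)})$ gives an operator
\[
R^{t,s}_v\colon\cF_t\to\cF_s,\qquad R_v^{t,s}e_t(g)=e^{-(t-s)\psi(g)+b(g)\cdot v}e_s(g).
\]
It has norm at most $\exp(\|v\|^2/(4(t-s)))$ and depends holomorphically on $v\in\ell^2(\Gamma)$. For $s<r<t$ we have $R^{t,s}_{v+w}=R^{r,s}_wR^{t,r}_v$. Define
\[
L_h^{t,s}:=\frac{d}{d\epsilon}\Big|_{\epsilon=0}(R^{t,s}_{-\epsilon\delta_h})^*R^{t,s}_{\epsilon\delta_h}\in\mathbb B(\cF_t).
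\]
Then $\langle L_h^{t,s}e_t(g),e_t(k)\rangle=\phi_h^{t,s}(k,g)$. As a function of $s\in[0,t)$, the operator $L_h^{t,s}$ is locally bounded and weakly continuous.

Let $\cK$ be a tempered $(C,\Gamma)$-module. Put $\cH_t:=\cK\otimes\cF_t$, and denote its representation by $U$. Let $\cS_t$ be the largest submodule of $\cH_t$ that is disjoint from $\cK\otimes\ell^2(\Gamma)$. We call it the \emph{singular part}, and write $z_t$ for the projection onto it. Its complement is contained in a multiple of $\cK\otimes\ell^2(\Gamma)$. Operators on $\cF_t$ are understood to act on the second leg of $\cH_t$.

\begin{Lem}\label{sing}
For $0<s<t$, $v\in\ell^2(\Gamma)$ and $h\in\Gamma$, we have $R_v^{t,s}\cS_t\subset\cS_s$ and $z_tL_h^{t,s}z_t=0$.
\end{Lem}
\begin{proof}
By (T1), $\cS_s^\perp\otimes\cF_{t-s}$ is contained in a multiple of $\cK\otimes\ell^2(\Gamma)$. Hence the intertwining isometry $\cH_t\to\cH_s\otimes\cF_{t-s}$ maps $\cS_t$ into $\cS_s\otimes\cF_{t-s}$. This gives the first assertion.

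For the second, fix $0<s_0<s_1<t$ and put $L:=\int_{s_0}^{s_1}L_h^{t,s}\,ds$. Let $V\colon\cK\to\cH_t$ be the isometry $\xi\mapsto\xi\otimes e_t(1)$. For $x\in C_c(\Gamma,C)$ we have $U(x)V\xi=\sum_g\rho(x_g)\xi\otimes e_t(g)$, so $V^*U(x)^*LU(x)V=\rho(T(x))$. Since $\cK$ is tempered, Proposition \ref{ineq} gives
\begin{equation}\label{est}
\|V^*U(x)^*LU(x)V\|\leq\sqrt{\pi t}\,\|x\|\,\|E(xx^*)\|^{1/2}.
\end{equation}

The direct sum $\cH_t\oplus(\cK\otimes\ell^2(\Gamma))$ is a tempered module, and $z_t\oplus0$ lies in the von Neumann algebra generated by its representation. By Kaplansky's theorem there is a net $x_\alpha\in C_c(\Gamma,C)$, contractive for the reduced norm, that converges $*$-strongly to $z_t\oplus0$. Put $d_\alpha:=E(x_\alpha x_\alpha^*)\in C$. Compressing to $\cK\otimes\delta_1$ in the second summand shows that $\rho(d_\alpha)\to0$ strongly.

Fix $\eta>0$ and put $x_\alpha':=(1+d_\alpha/\eta)^{-1/2}x_\alpha$. Then $\|x'_\alpha\|\leq1$, $U(x_\alpha')\to z_t$ strongly, and $\|E(x_\alpha'x_\alpha'^*)\|\leq\eta$. For $y\in C_c(\Gamma,C)$, apply (\ref{est}) to $x_\alpha'y$ and pass to the limit:
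\[
\|V^*U(y)^*z_tLz_tU(y)V\|\leq\sqrt{\pi t\eta}\,\|y\|^2.
\]
As $\eta$ is arbitrary, the left side vanishes. The vectors $U(y)V\xi$ span a dense subspace of $\cH_t$, so polarization in $y$ gives $z_tLz_t=0$. Finally, differentiate in $s_1$.
\end{proof}

\subsection{\bf Spectral measures on the affine space}

\begin{Thm}\label{position}
Let $\cK$ be a tempered $(C,\Gamma)$-module. If $\cS_t\neq0$ for some $t>0$, then a non-zero submodule of $\cK$ has a covariant spectral measure on the affine space $K$.
\end{Thm}
\begin{proof}
Take $\zeta,\zeta'\in\cS_t$ and $0<s<r<t$. For $v,v'\in\ell^2(\Gamma)$, Lemma \ref{sing} gives
\[
\frac d{d\epsilon}\Big|_{\epsilon=0}\big\langle R^{t,s}_{v+\epsilon\delta_h}\zeta,R^{t,s}_{v'-\epsilon\delta_h}\zeta'\big\rangle=\big\langle L_h^{r,s}R_v^{t,r}\zeta,R_{v'}^{t,r}\zeta'\big\rangle=0,
\]
because both vectors on the right belong to $\cS_r$. So $\langle R_v^{t,s}\zeta,R_{v'}^{t,s}\zeta'\rangle$ is unchanged by $(v,v')\mapsto(v+w,v'-w)$ for finitely supported $w\in K$. By continuity the same holds for all $w\in K$.

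Put $A_v:=R_v^{t,0}\colon\cH_t\to\cK$. The operators $(R_{v'}^{t,s})^*R_v^{t,s}$ converge weakly to $A_{v'}^*A_v$ as $s\downarrow0$. Hence the holomorphic function $w\mapsto\langle A_{v+w}\zeta,A_{v'-\bar w}\zeta'\rangle$ on $\ell^2(\Gamma)$ is constant on real vectors, and is therefore constant. In particular,
\begin{equation}\label{iso}
\langle A_{v+iw}\zeta,A_{v'+iw}\zeta'\rangle=\langle A_v\zeta,A_{v'}\zeta'\rangle\qquad(w\in K).
\end{equation}

Let $\cK_0$ be the closed span of all $A_v\zeta$ with $v\in\ell^2(\Gamma)$ and $\zeta\in\cS_t$. It is non-zero, since exponential vectors are total. By (\ref{iso}), the formula $\Theta(w)A_v\zeta:=A_{v+iw}\zeta$ defines a strongly continuous unitary representation of the additive group $K$ on $\cK_0$.

Each $A_v$ intertwines the actions of $C$. Testing on the vectors $e_t(k)$ gives
\[
A_vU(u_g)=e^{-t\psi(g)+b(g)\cdot v}\,\rho_g\,A_{\lambda_g^{-1}(v-2tb(g))}.
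\]
It follows that $\cK_0$ is a submodule, that $\Theta$ commutes with $\rho(C)$, and that
\begin{equation}\label{weyl}
\rho_g^*\Theta(w)\rho_g=e^{ib(g)\cdot w}\,\Theta(\lambda_g^{-1}w).
\end{equation}

Let $Q_h$ be the self-adjoint generator of $\epsilon\mapsto\Theta(\epsilon\delta_h)$. Let $P$ be the joint spectral measure of $(Q_h)_{h\in\Gamma}$ on $\mathbb R^\Gamma$. The vector $Q_hA_v\zeta$ is obtained by pairing the second leg of $\zeta$ with the derivative of $v\mapsto\Exp(\bar v/\sqrt{2t})$ in the direction $\delta_h$. These derivatives are the images of an orthonormal basis under a bounded map. Hence $\sum_h\|Q_hA_v\zeta\|^2<\infty$.

Such vectors are total in $\cK_0$, so $P$ is concentrated on $K$. Thus $\Theta(w)=\int_Ke^{iy\cdot w}\,dP(y)$, and (\ref{weyl}) says that $P$ is covariant for the action $g\cdot y=b(g)+\lambda_gy$.
\end{proof}

\section{\bf Permanence of Exactness and Weak Exactness}

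We now apply Theorem \ref{position} to ghosts. One cocycle shows that a ghost is induced from point stabilizers. Repeating this as often as possible leads to the family $\cG(\Gamma)$.

\subsection{\bf Reduction to subgroups}\label{reduction}

Fix an equivariant quotient map $C\to D$.

\begin{Pro}\label{onestep}
Let $\cK$ be a ghost such that $\rho(C)'$ has a faithful normal state. For every cocycle $b\colon\Gamma\to K$, there is an atomic covariant spectral measure on $K$ acting on $\cK$.
\end{Pro}
\begin{proof}
Suppose $\cK\neq0$ and $\cS_t=0$ for all $t>0$. Then each $\cH_t$ is contained in a multiple of $\cK\otimes\ell^2(\Gamma)$, so it is tempered over $D$ by (T1). For $x\in C_c(\Gamma,D)$ we have
\[
V^*U(x)V=\sum_ge^{-t\psi(g)}\rho(x_g)\longrightarrow\rho(x)\qquad(t\to0).
\]
So $\cK$ is tempered over $D$, which is impossible.

By Theorem \ref{position}, every non-zero submodule of $\cK$ thus contains a non-zero submodule with a covariant spectral measure on $K$. A maximal orthogonal family of such submodules spans $\cK$. The sum of their spectral measures is atomic by Lemma \ref{atomic}.
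\end{proof}

\begin{Thm}\label{tempered}
Let $\cK$ be a $(D,\Gamma)$-module that is tempered over $C$. If $\cK$ is a tempered $(D,H)$-module for every $H\in\cG(\Gamma)$, then it is a tempered $(D,\Gamma)$-module.
\end{Thm}
\begin{proof}
Suppose not. Passing to a submodule, we may assume that $\cK$ is a non-zero ghost with a cyclic unit vector $\xi$. A convex combination of the vector states of all $\rho_g\xi$, with positive weights, is a faithful normal state $\varphi$ on $\rho(C)'$.

Call a \emph{system} a countable doubly proper $\Gamma$-set $Y$ together with a covariant spectral measure $(P_y)_{y\in Y}$ such that every $P_y$ is non-zero. The one-point set gives a system. A system $Y_1$ \emph{refines} $Y$ if there is an equivariant map $Y_1\to Y$ carrying the first spectral measure to the second. The weight
\[
w(Y):=\sum_{y\in Y}\varphi(P_y)^2
\]
does not increase under refinement. It decreases strictly unless the map is bijective.

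We claim that some system has no proper refinement. Choose systems $Y_n$ such that $Y_{n+1}$ refines $Y_n$, and $w(Y_{n+1})$ is within $1/n$ of the infimum of the weights of all refinements of $Y_n$. Their spectral measures define a covariant spectral measure on the doubly proper space $\varprojlim Y_n$. It is atomic by Lemma \ref{atomic}, so its atoms form a system $Y$ that refines every $Y_n$. Any refinement of $Y$ has weight at least $w(Y_{n+1})-1/n\geq w(Y)-1/n$ for all $n$. This proves the claim.

Take $y\in Y$ and put $H:=\Gamma_y$. Since $Y$ is doubly proper, $H$ is almost malnormal. By (T2), $P_y\cK$ is a non-zero ghost for $H$.

Suppose $\bet(H)>0$, and take an unbounded cocycle $H\to\ell^2_{\mathbb R}(H)$. Proposition \ref{onestep} gives an atomic covariant spectral measure $(P'_v)_{v\in Y_0}$ on $P_y\cK$, where $Y_0\subset\ell^2_{\mathbb R}(H)$ is the set of atoms. As $H$ has no fixed point, $Y_0$ has more than one element. Replace the orbit $\Gamma y$ in $Y$ by $\Gamma\times_HY_0$, with the projections $\rho_gP'_v\rho_g^*$.

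Two distinct points of the new set either lie over distinct points of $Y$, or lie in one translate of $Y_0$. In both cases their joint stabilizer is finite. So we obtain a proper refinement of $Y$, a contradiction.

Hence $H\in\cG(\Gamma)$. By assumption $P_y\cK$ is then a tempered $(D,H)$-module, which is impossible for a non-zero ghost.
\end{proof}

\subsection{\bf Crossed products and groups}

\begin{Thm}\label{weak}
Let $\Gamma$ act on a $C^*$-algebra $A$, and let $A\rtimes_r\Gamma$ be contained in a von Neumann algebra $N$. Suppose that $A\rtimes_rH$ is weakly exact in $N$ for every $H\in\cG(\Gamma)$. Then $A\rtimes_r\Gamma$ is weakly exact in $N$. If moreover $N_*$ is separable, the $\sigma$-weak closure of $A\rtimes_r\Gamma$ is weakly exact.
\end{Thm}
\begin{proof}
Let $J$ be an ideal in $B$. Put $C:=A\otimes B$ and $D:=A\otimes(B/J)$, with $\Gamma$ acting on the first leg. Take a representation of $(A\rtimes_r\Gamma)\otimes B=C\rtimes_r\Gamma$ that is $\sigma$-weakly continuous on $A\rtimes_r\Gamma$ and vanishes on $(A\rtimes_r\Gamma)\otimes J$.

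The trivial subgroup belongs to $\cG(\Gamma)$, so the hypothesis makes this representation a $(D,\Gamma)$-module. For $H\in\cG(\Gamma)$, the hypothesis says that it is a tempered $(D,H)$-module. By Theorem \ref{tempered}, it is continuous on $D\rtimes_r\Gamma=(A\rtimes_r\Gamma)\otimes(B/J)$. The last assertion follows from \cite[Corollary 3.1.5]{Is}.
\end{proof}

\begin{Cor}\label{exact}
A group $\Gamma$ is exact if and only if every $H\in\cG(\Gamma)$ is exact. Equivalently, $L\Gamma$ is weakly exact if and only if $LH$ is weakly exact for every $H\in\cG(\Gamma)$.
\end{Cor}
\begin{proof}
Exactness passes to subgroups. For the converse, apply Theorem \ref{weak} with $A=\mathbb C$ and $N=C^*_\lambda(\Gamma)^{**}$. The reformulation follows from \cite[Corollary 3]{Oz07}.
\end{proof}

\section{\bf Application to Condition (AO)}

For a family $\cG$ of subgroups, let $X_\cG\subset\beta\Gamma$ be the complement of the union of the closures of all sets $sHt$, where $H\in\cG$ and $s,t\in\Gamma$. This compact space is the spectrum of $\ell^\infty(\Gamma)/c_0(\Gamma;\cG)$. The group $\Gamma$ is \emph{bi-exact relative to $\cG$} if it is exact and the left-right action of $\Gamma\times\Gamma$ on $X_\cG$ is amenable \cite[Proposition 15.2.3]{BO}. It is \emph{bi-exact} if this holds for $\cG=\{\{1\}\}$, in which case $X_\cG=\partial\Gamma$.

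We shall repeat the reduction of Section 4, with measures on $\partial\Gamma$ in place of modules.

\subsection{\bf Amenable and wild measures}

In this subsection $\Gamma$ is exact. Let $\nu$ be a finite Radon measure on $\partial\Gamma$ that is quasi-invariant under left and right translations. Let $H,H'\leq\Gamma$, and let $Z$ be a Borel set with $HZH'=Z$. We say $Z$ is \emph{$(H,H')$-amenable} if there are Borel maps $\mu_n\colon Z\to\Prob(\Gamma)$ such that
\[
\|\mu_n(sxt)-s\mu_n(x)\|\longrightarrow0\quad\text{in measure on }Z\qquad(s\in H,\ t\in H').
\]
For $H=H'=\Gamma$ we just say \emph{amenable}. We call $\nu$ \emph{wild} if it is non-zero and every amenable invariant set is null.

A countable union of amenable sets is amenable. So if $\partial\Gamma$ is not amenable for $\nu$, the restriction of $\nu$ to some invariant set is wild.

For a map $\mu\colon\Gamma\to\Prob(\Gamma)$, let $D_\mu^{s,t}\in C(\beta\Gamma)$ be the extension of $g\mapsto\|\mu(sgt)-s\mu(g)\|$. We say $\mu$ has \emph{finite range of support} if all $\mu(g)$ are supported in one finite set. In that case $\mu$ extends continuously to $\beta\Gamma$.

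\begin{Lem}\label{basic}
\begin{itemize}
\item[$(1)$] $Z$ is $(H,H')$-amenable if and only if there are maps $\mu_n\colon\Gamma\to\Prob(\Gamma)$ with $D_{\mu_n}^{s,t}\to0$ in measure on $Z$ for all $s\in H$ and $t\in H'$. These maps can be chosen with finite range of support.
\item[$(2)$] Suppose $Z$ is $(H,H')$-amenable and the sets $gZg'^{-1}$ are disjoint for distinct $(gH,g'H')$. Then their union is amenable.
\item[$(3)$] If $\nu$ is wild, then so is its image under $x\mapsto x^{-1}$.
\end{itemize}
\end{Lem}
\begin{proof}
(1) A Borel map $Z\to\Prob(\Gamma)$ can be approximated in measure by extensions of maps with finite range of support. With quasi-invariance and a diagonal argument, this gives one direction.

For the other, exactness provides maps $\zeta_n\colon\Gamma\to\Prob(\Gamma)$ with finite range of support such that $\sup_h\|\zeta_n(sh)-s\zeta_n(h)\|\to0$ for all $s$ \cite[Section 5.1]{BO}. Replace $\mu_n(g)$ by $\sum_h\mu_n(g)(h)\zeta_n(h)$. The new map has finite range of support, and $D_{\mu_n}^{s,t}$ increases by at most the above supremum.

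(2) Fix coset representatives $g,g'$, and extend the maps by $\mu_n(gxg'^{-1}):=g\mu_n(x)$.

(3) For $\mu'(g):=g\mu(g^{-1})$ we have $D_{\mu'}^{s,t}(x)=D_\mu^{t^{-1},s^{-1}}(x^{-1})$. Now apply (1).
\end{proof}

A \emph{pair of positions} in a doubly proper space $Y$ consists of Borel maps $p,p'\colon\partial\Gamma\to Y$, defined almost everywhere, such that
\[
p(sxt)=s\,p(x),\qquad p'(sxt)=t^{-1}p'(x)\qquad(s,t\in\Gamma).
\]
We put $Z_{y,y'}:=\{x\mid p(x)=y,\ p'(x)=y'\}$. Note that $gZ_{y,y'}g'^{-1}=Z_{gy,g'y'}$.

\begin{Lem}\label{coset}
Let $\nu$ be wild and let $p,p'$ be a pair of positions in $Y$. Then $p_*\nu$ and $p'_*\nu$ are atomic and have the same atoms. Up to a null set, $Z_{y,y'}$ is contained in the closure of $\{g\in\Gamma\mid gy'=y\}$.
\end{Lem}
\begin{proof}
The set of $x$ for which $p(x)$ is not an atom is invariant. Composing $p$ with the maps of Lemma \ref{diffuse} shows that it is amenable, hence null. By Lemma \ref{basic}(3), the same argument applies to $x\mapsto p'(x^{-1})$. So both measures are atomic.

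Fix $y,y'$, and let $Z$ be the intersection of $Z_{y,y'}$ with the closure of $\{g\mid gy'\neq y\}$. For $g$ in the latter set put $\mu(g):=m(y,gy')$, and define $\mu$ arbitrarily elsewhere. Then $D_\mu^{s,t}$ vanishes on $Z$ for $s\in\Gamma_y$ and $t\in\Gamma_{y'}$. By Lemma \ref{basic}(1) and (2), the union of the translates of $Z$ is amenable. Hence $Z$ is null, which proves the last assertion.

In particular, $p(x)$ and $p'(x)$ lie in the same orbit for almost every $x$. Both sets of atoms are invariant, so they coincide.
\end{proof}

\begin{Pro}\label{wild}
Let $\nu$ be a wild measure on $\partial\Gamma$. Then there are $H\in\cG(\Gamma)$ and a Borel set $Z\subset\partial H$ such that $\nu|_Z$ is a wild measure for $H$.
\end{Pro}
\begin{proof}
Here a \emph{system} is a pair of positions in a countable doubly proper set $Y$ in which every point is an atom. A refinement is given by an equivariant map compatible with both positions. The weight is $\sum_y\nu(p^{-1}(y))^2$.

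For a sequence of successive refinements, Lemma \ref{coset} shows that the pair of positions in the inverse limit again defines a system. So the argument in the proof of Theorem \ref{tempered} gives a system $(Y,p,p')$ with no proper refinement.

Take $y\in Y$, and put $H:=\Gamma_y$ and $Z:=Z_{y,y}$. Then $H$ is almost malnormal. By Lemma \ref{coset}, up to null sets, $Z\subset\partial H$ and $p^{-1}(\Gamma y)$ is the disjoint union of the sets $gZg'^{-1}$ over $g,g'\in\Gamma/H$. In particular $Z$ is not null. By Lemma \ref{basic}(2), $\nu|_Z$ is wild for $H$.

It remains to show that $\bet(H)=0$. Otherwise take an unbounded cocycle $b\colon H\to\ell^2_{\mathbb R}(H)$. Let $Z_\infty$ be the set of $x\in\partial H$ with $\lim_{g\to x}\|b(g)\|=\infty$. It is invariant under translations and inversion. For $s,t\in H$ we have
\[
\|b(sgt)-\lambda_sb(g)\|\leq\|b(s)\|+\|b(t)\|.
\]
So for $\mu(g):=|b(g)|^2/\|b(g)\|^2$, defined arbitrarily where $b(g)=0$, the functions $D_\mu^{s,t}$ vanish on $Z_\infty$. Hence $Z\cap Z_\infty$ is null.

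For $x\in\partial H\setminus Z_\infty$, let $q(x)$ be the weak limit of $b(g)$ as $g\to x$, and put $q'(x):=q(x^{-1})$. We have $b(sgt)=s\cdot b(g)+\lambda_{sg}b(t)$, and the last term tends weakly to $0$. Therefore $q,q'$ is a pair of positions for $H$ in the affine space $\ell^2_{\mathbb R}(H)$. By Lemma \ref{coset}, on $Z$ both take values in a countable invariant set $Y_0$ of atoms. This set has more than one point, since $b$ is unbounded.

Replace $\Gamma y$ by $\Gamma\times_HY_0$, and define new positions on $p^{-1}(\Gamma y)$ by
\[
p_1(gxg'^{-1}):=[g,q(x)],\qquad p_1'(gxg'^{-1}):=[g',q'(x)]\qquad(x\in Z).
\]
These are well defined by the equivariance of $q$ and $q'$. As before, pairs of distinct points of the new set have finite stabilizers. We obtain a proper refinement of $(Y,p,p')$, a contradiction.
\end{proof}

\subsection{\bf Bi-exactness and main theorem}

\begin{Thm}\label{biexact}
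\begin{itemize}
\item[$(1)$] Every exact group $\Gamma$ is bi-exact relative to $\cG(\Gamma)$.
\item[$(2)$] A group $\Gamma$ is bi-exact if and only if every $H\in\cG(\Gamma)$ is bi-exact.
\end{itemize}
\end{Thm}
\begin{proof}
Let $\Gamma$ be exact, and let $X\subset\partial\Gamma$ be a closed set that is invariant under translations and inversion. We first show that if $X$ carries no wild measure, then the action of $\Gamma\times\Gamma$ on $X$ is amenable.

Fix a finite set $F\subset\Gamma$ and $\epsilon>0$. Let $\mathcal C$ be the set of real $f\in C(X)$ that dominate $\sum_{s,t\in F}D_\mu^{s,t}$ for some $\mu$ with finite range of support. This set is convex. Suppose no $f\in\mathcal C$ satisfies $f<\epsilon$ on $X$. By the Hahn--Banach theorem, there is a probability measure $\nu_0$ on $X$ with $\int f\,d\nu_0\geq\epsilon$ for all $f\in\mathcal C$.

Let $\nu$ be a convex combination, with positive weights, of all translates of $\nu_0$. Since no restriction of $\nu$ is wild, $X$ is amenable for $\nu$. Lemma \ref{basic}(1) then gives $f_n\in\mathcal C$ with $\int f_n\,d\nu_0\to0$, a contradiction.

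So there are continuous maps $\mu_n\colon X\to\Prob(\Gamma)$ with $\|\mu_n(sxt)-s\mu_n(x)\|\to0$ uniformly on $X$ for all $s,t$. The maps $x\mapsto\mu_n(x)\otimes\mu_n(x^{-1})\in\Prob(\Gamma\times\Gamma)$ show that the left-right action is amenable.

(1) The space $X_{\cG(\Gamma)}$ is contained in $\partial\Gamma$ and is disjoint from $\partial H$ for every $H\in\cG(\Gamma)$. By Proposition \ref{wild}, it carries no wild measure.

(2) Bi-exactness passes to subgroups. Conversely, suppose every $H\in\cG(\Gamma)$ is bi-exact. Then $\Gamma$ is exact by Corollary \ref{exact}. For $H\in\cG(\Gamma)$, take the first marginals of the maps $\partial H\to\Prob(H\times H)$ that witness amenability. They show that $\partial H$ carries no wild measure for $H$. By Proposition \ref{wild}, $\partial\Gamma$ carries no wild measure either.
\end{proof}

\begin{Cor}\label{cocycle}Let $b$ be a cocycle of $\Gamma$ into a multiple of the regular representation. If all subgroups on which $b$ is bounded are exact (respectively, bi-exact), then $\Gamma$ is exact (respectively, bi-exact). If $b$ is proper, then $\Gamma$ is bi-exact.
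\end{Cor}
\begin{proof}
Amenable groups are bi-exact, and by Lemma \ref{bounded} the cocycle is bounded on every non-amenable member of $\cG(\Gamma)$. So Corollary \ref{exact} and Theorem \ref{biexact} apply. A proper cocycle is bounded only on finite subgroups.
\end{proof}

\subsection{\bf Relative commutants and prime factors}\label{factors}

We finish by inserting Theorem \ref{biexact} into the results of \cite{Is}. The symbol $\preceq$ denotes Popa's intertwining relation.

\begin{Cor}
\begin{itemize}
\item[$(1)$] Let an exact group $\Gamma$ act on an injective tracial von Neumann algebra $A$ with separable predual, preserving the trace, and put $M:=A\mathbin{\bar\rtimes}\Gamma$. Let $N\subset M$ be an injective von Neumann subalgebra. Then either $N'\cap M$ is injective, or $N\preceq_MA\mathbin{\bar\rtimes}H$ for some $H\in\cG(\Gamma)$.
\item[$(2)$] Suppose every non-amenable subgroup of $\Gamma$ has positive first $\ell^2$-Betti number. Then $L\Gamma$ is weakly exact and satisfies condition {\rm(AO)}. For every non-singular action $\Gamma\curvearrowright(X,\mu)$ on a standard probability space, each non-injective subfactor with expectation of $L^\infty(X)\mathbin{\bar\rtimes}\Gamma$ is prime.
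\end{itemize}
\end{Cor}
\begin{proof}
The dichotomy in (1) is \cite[Theorem 5.3.3]{Is} for a group that is bi-exact relative to $\cG(\Gamma)$, so Theorem \ref{biexact}(1) applies. In (2), every member of $\cG(\Gamma)$ is amenable, so $\Gamma$ is bi-exact by Theorem \ref{biexact}(2). This gives weak exactness and condition (AO) \cite[Chapter 15]{BO}. The last statement holds for all bi-exact groups by \cite[Corollary 5.4.1]{Is}.
\end{proof}

\end{document}
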